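\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\nphi}{\nabla_{\!\phi}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Global regularity up to dimension nine]
{Global regularity of semi-stable solutions for arbitrary
nonlinearities up to dimension nine}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study semi-stable solutions of $-\Delta u=f(u)$ with zero Dirichlet
data in a bounded domain of $\R^n$. In the optimal range $n\le 9$, we prove
a H\"older estimate up to the boundary, in terms of the Dirichlet energy,
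which is valid for every $C^1$ nonlinearity and is independent of it. The
domain need not be convex. It is of class $C^{1,1}$ for nonnegative
solutions, and $C^3$ in general. The H\"older estimates up to the boundary
known so far in this range required $f$ to be nonnegative, nondecreasing,
and convex. We deduce that, for $n\le 9$, the extremal solution is classical
for every positive superlinear nonlinearity in every bounded $C^{1,1}$
domain.
\end{abstract}

\maketitle

\section{Introduction and results}

Throughout the paper $f\in C^1(\R)$, $F(s)=\int_0^s f$, and
$\Omega\subset\R^n$, $n\ge2$, is a bounded domain of class $C^{1,1}$.
The critical points of the energy $\int_\Omega \frac12|\nabla u|^2-F(u)\,dx$
among functions vanishing on $\partial\Omega$ solve
\begin{equation}\label{problem}
\left\{
\begin{array}{rcll}
-\Delta u&=&f(u)&\text{in }\Omega\\
u&=&0&\text{on }\partial\Omega.
\end{array}\right.
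\end{equation}
A solution is {\it classical} if it lies in
$C^2(\Omega)\cap C(\overline\Omega)$. By linear theory it then belongs to
$W^{2,p}(\Omega)\cap W^{3,p}_{\loc}(\Omega)$ for all $p<\infty$, and hence to
$C^1(\overline\Omega)$. It is {\it semi-stable} (many authors say stable) if
\begin{equation}\label{stab}
Q(\xi):=\int_\Omega|\nabla\xi|^2-f'(u)\xi^2\,dx\ge0
\qquad\text{for all }\xi\in H^1_0(\Omega).
\end{equation}
Bounded local minimizers of the energy have this property.

Cabr\'e \cite{C10} proved that, when $2\le n\le4$ and $f$ and $\Omega$ are
smooth, every positive semi-stable solution satisfies
\begin{equation}\label{cabre}
\|u\|_{L^\infty(\Omega)}\le t+\frac Ct|\Omega|^{(4-n)/(2n)}
\Big(\int_{\{u<t\}}|\nabla u|^4\,dx\Big)^{1/2}
\quad\text{for all }t>0,
\end{equation}
with $C$ universal. Our main result extends this bound to all $n\le9$ and
strengthens it to a H\"older estimate up to the boundary. As in \cite{C10},
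nothing is assumed on the sign, monotonicity, convexity, or growth of $f$.

\begin{theorem}\label{Thm1}
Let $2\le n\le9$, let $f$ be any $C^1$ function, and let
$\Omega\subset\R^n$ be any bounded $C^{1,1}$ domain. Let $u$ be a classical
semi-stable solution of \eqref{problem}. Assume that $u\ge0$, or else that
$\Omega$ is of class $C^3$. Then
\begin{equation}\label{main}
\|u\|_{C^\alpha(\overline\Omega)}\le C_\Omega\|\nabla u\|_{L^2(\Omega)}
\end{equation}
and, for every $t>0$,
\begin{equation}\label{main4}
\|u\|_{C^\alpha(\overline\Omega)}\le t+\frac{C_\Omega}{t}
\Big(\int_{\{|u|<t\}}|\nabla u|^4\,dx\Big)^{1/2}.
\end{equation}
Here $\alpha\in(0,1)$ depends only on $n$, and $C_\Omega$ only on $\Omega$.
\end{theorem}

Both estimates fail for $n\ge10$. In that case the minimal solutions of
$-\Delta u=\lambda e^u$ in $B_1$ increase to $-2\log|x|$, see \cite{JL,D},
while their gradients are bounded by $2/|x|\in L^4(B_1)$. Note that our
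constant depends on the shape of $\Omega$, whereas the one in \eqref{cabre}
depends only on its volume.

Dimension nine was first reached, for a general class of nonlinearities and
without radial symmetry, by Cabr\'e, Figalli, Ros-Oton, and Serra
\cite{CFRS}. They proved an interior H\"older estimate for $f\ge0$. They also
proved that $\|u\|_{C^\alpha(\overline\Omega)}\le C_\Omega\|u\|_{L^1(\Omega)}$
in $C^3$ domains when $f$ is nonnegative, nondecreasing, and convex. Under the
same three hypotheses, Cabr\'e \cite{C22} gave a quantitative proof for flat
boundaries, and Erneta \cite{E} treated $C^{1,1}$ domains, as well as variable
coefficients (which we do not consider).

In the interior, the sign condition on $f$ was removed by Peng, Zhang, and
Zhou \cite{PZZ} for $n\le5$, and very recently by Huang, Zhou, and Zou
\cite{HZZ} for $n\le9$. The interior counterpart of \eqref{main} is therefore
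due to them. In convex domains, interior bounds and moving planes give global
$L^\infty$ bounds for positive solutions.

What is new in Theorem~\ref{Thm1} is the estimate at the boundary. Whether the
three hypotheses on $f$ could be relaxed there is listed as an open problem
in \cite[\S3.5.5]{C26}; see also \cite[Open Problem 2]{C17}. The authors of
\cite{HZZ} announce future work on boundary regularity, which we have not seen.

Our main application concerns the problem
\begin{equation}\label{gelfand}
-\Delta u=\lambda g(u)\ \text{ and }\ u\ge0\ \text{ in }\Omega,
\qquad u=0\ \text{ on }\partial\Omega,
\end{equation}
where $\lambda>0$ and
\begin{equation}\label{hypg}
g\in C^1([0,\infty)),\qquad g>0,\qquad \lim_{s\to\infty}g(s)/s=\infty.
\end{equation}
Let $\lambda^*\in(0,\infty)$ be the supremum of the $\lambda$ for which
\eqref{gelfand} has a classical solution. For $\lambda<\lambda^*$ there is a
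smallest one, $u_\lambda$, which is semi-stable and increases with $\lambda$
(see Remark~\ref{rem}). The {\it extremal solution} is
$u^*=\lim_{\lambda\uparrow\lambda^*}u_\lambda$.

Brezis \cite{B} asked whether $u^*$ is bounded in low dimensions. For
nondecreasing convex $g$, this was proved by Nedev \cite{N} for $n\le3$, by
Villegas \cite{V} for $n=4$, and in \cite{CFRS} for $n\le9$. For nondecreasing
$g$ which is not convex, \cite{C10} covers $n=2$ and convex domains with
$n\le4$, and leaves nonconvex domains as an open question. Aghajani \cite{Ag}
and Kumagai \cite{K} obtained results in general domains under other
structural conditions on $g$. We need neither convexity nor monotonicity.

\begin{theorem}\label{Thm2}
Let $2\le n\le9$, let $\Omega\subset\R^n$ be a bounded $C^{1,1}$ domain, and
let $g$ satisfy \eqref{hypg}. Then $u^*$ is bounded, and it is a classical
solution of \eqref{gelfand} with $\lambda=\lambda^*$.
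\end{theorem}

To our knowledge this is new in every dimension $3\le n\le9$, even for
nondecreasing $g$ and smooth $\Omega$.

\begin{remark}\label{rem}
{\rm
The facts quoted about $u_\lambda$ are usually stated for nondecreasing $g$
(see \cite{D}), but they do not depend on this. For small $\lambda$ the
torsion function of $\Omega$ is a supersolution, so $\lambda^*>0$. Since
$g(s)\ge cs$ for some $c>0$, testing with the first Dirichlet eigenfunction
gives $\lambda^*<\infty$. As $g>0$, zero is a subsolution and a solution for
one parameter is a supersolution for all smaller ones. Monotone iteration
from zero, with $-\Delta+k$ and $k$ large, then produces a solution
$u_\lambda$ lying below every bounded nonnegative supersolution. If the first
eigenvalue of $-\Delta-\lambda g'(u_\lambda)$ were negative, with
eigenfunction $\varphi>0$, then $u_\lambda-\eps\varphi$ would be a
supersolution for small $\eps>0$, and nonnegative by Hopf's lemma. This
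contradicts the minimality of $u_\lambda$.
}
\end{remark}

Theorem~\ref{Thm2} follows from the next result, in which the energy is
replaced by the $L^1$ norm. Part (i) applies in particular to every $f\ge0$.
Part (ii) is the global H\"older estimate of \cite{CFRS,E} for the Laplacian,
without the convexity of $f$.

\begin{theorem}\label{Thm3}
Let $2\le n\le9$, let $\Omega\subset\R^n$ be a bounded $C^{1,1}$ domain, and
let $u\ge0$ be a classical semi-stable solution of \eqref{problem}, with
$f\in C^1$. Let $\alpha$ be as in Theorem~\ref{Thm1}.

{\rm (i)} If $F\ge-K$ in $[0,\infty)$ for some $K\ge0$, then
$$
\|u\|_{C^\alpha(\overline\Omega)}^2\le
C_\Omega\Big(K+M\max_{[0,M]}f^+\Big),
\qquad\text{where }M=C_\Omega\|u\|_{L^1(\Omega)}.
$$

{\rm (ii)} If $f$ is nonnegative and nondecreasing in $[0,\infty)$, then
$$
\|u\|_{C^\alpha(\overline\Omega)}\le C_\Omega\|u\|_{L^1(\Omega)}.
$$
\end{theorem}

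Monotonicity cannot be dropped from (ii). Indeed, for $f(s)=k((1-s)^+)^2$ the
solution of \eqref{problem} is semi-stable, takes values in $[0,1]$, and tends
to $1$ in measure as $k\to\infty$, so its H\"older norm blows up. The same
example shows that the right hand side of \eqref{main} cannot be replaced by
a Lebesgue norm of $u$. We do not know whether
$\|u\|_{L^\infty}\le C_\Omega\|u\|_{L^1}$ holds in nonconvex domains, with a
constant independent of $f$, assuming only $f\ge0$.

Let us describe the proof of Theorem~\ref{Thm1}. Semi-stability provides a
positive solution $\phi$ of the linearized equation, and
$Q(\xi)\ge\int|\nphi\xi|^2$, where $\nphi\xi=\phi\nabla(\xi/\phi)$. Following
\cite{CFRS}, we test with $\xi=c\,|x|^{(2-n)/2}$, suitably cut off, where
$c=x\cdot\nabla u$. Instead of discarding $Q(\xi)$ we keep it. For $n\le9$
this bounds $\int|x|^{2-n}|\nphi c|^2$, so that $\nphi c$ is small at most
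scales. On the other hand,
$$
2\Delta u=(\Delta+f'(u))c=\phi^{-1}\dv(\phi\,\nphi c).
$$
The key step, Proposition~\ref{prop-harm}, shows that if $\nphi c$ is small
then $u$ is close in $H^1$ to a harmonic function, although we have no control
on $\phi$. This is first proved in balls, in a scale invariant form with an
additive error. It can therefore be summed over a Whitney covering, and it
gives harmonic approximation up to the boundary. No limit of solutions is ever
taken at the boundary.

The closest earlier argument is the interior rigidity result of \cite{HZZ}.
Two of its ideas are also central here: writing reaction terms as divergences
of fields that are small in $L^1$, and then applying the weak $(1,1)$ estimate
for singular integrals. The local density $|\nphi c|^2$ and the Whitney
summation are what allow us to reach the boundary. We argue by compactness in
balls, so our exponent $\alpha$ is not explicit, unlike those of
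\cite{C22,HZZ}.

Section~2 is devoted to Theorem~\ref{Thm1}. Theorems~\ref{Thm3}
and~\ref{Thm2} are deduced in Section~3.

\section{Proof of the main estimate}

We write $u_j=\partial_ju$ and $u_{jk}=\partial_j\partial_ku$, and we sum over
repeated indices. The letter $C$ denotes constants depending only on $n$, and
$d=\dist(\cdot,\partial\Omega)$.

We will need the following form of Allard's strong constancy lemma \cite{A};
see also \cite{DR}. We include its short proof.

\begin{lemma}\label{allard}
Let $B$ be a ball and let $v_k\ge0$ be bounded in $L^1(B)$. Suppose that
$$
\partial_iv_k=\dv A_k^i+R_k^i\quad\text{in }\mathcal D'(B),\qquad i=1,\dots,n,
$$
where $A^i_k\in L^2(B;\R^n)$ tends to $0$ in $L^1(B)$ and $R_k^i$ is bounded in
$L^1(B)$. Then a subsequence of $v_k$ converges in $L^1_{\loc}(B)$.
\end{lemma}

\begin{proof}
Let $0\le\chi\in C_c^\infty(B)$. Then
$\partial_i(\chi v_k)=\dv(\chi A_k^i)+\widetilde R_k^i$, with
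$\widetilde R^i_k$ supported in $B$ and bounded in $L^1$. If $\Gamma$ is the
fundamental solution of $\Delta$, we have $\chi v_k=y_k+z_k$, where
$$
y_k=\partial_i\Gamma*\widetilde R_k^i,\qquad
z_k=\partial_i\dv\,(\Gamma*(\chi A_k^i)).
$$
Since $\nabla\Gamma\in L^1_{\loc}$, a subsequence of $y_k$ converges in
$L^1(B)$. Clearly $z_k\to0$ in distributions, and $z_k\to0$ in measure by the
Calder\'on--Zygmund weak $(1,1)$ estimate \cite[Chapter II]{S}. As $v_k\ge0$,
we have $z_k^-\le|y_k|$. Thus $z_k^-$ is equi-integrable, and tends to $0$ in
$L^1(B)$. Hence, for $0\le\zeta\in C_c^\infty(B)$,
$$
\int|z_k|\zeta=\int z_k\zeta+2\int z_k^-\zeta\longrightarrow0 .
$$
So $\chi v_k$ converges in $L^1_{\loc}(B)$, and a diagonal argument finishes
the proof.
\end{proof}

From now on $u$ is a classical semi-stable solution of \eqref{problem}, and
$Q(\cdot,\cdot)$ is the bilinear form associated with \eqref{stab}.
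Differentiating the equation gives
\begin{equation}\label{jacobi}
Q(u_j,\xi)=0\qquad\text{for all }\xi\in H^1_0(\Omega).
\end{equation}
Also, for $v\in H^1(\Omega)$ and Lipschitz $\eta$,
\begin{equation}\label{product}
Q(v\eta)=\int_\Omega v^2|\nabla\eta|^2+Q(v,v\eta^2).
\end{equation}

Where $\nabla u\ne0$, set $\nu=\nabla u/|\nabla u|$ and
$\A=|\nabla u|\,|D\nu|$. Elsewhere set $\A=0$. Since $D^2u=0$ a.e. in
$\{\nabla u=0\}$, we have almost everywhere
\begin{equation}\label{Aprop}
\A^2=|D^2u|^2-\big|\nabla|\nabla u|\big|^2,\qquad
|u_ju_{lk}-u_lu_{jk}|\le2|\nabla u|\A .
\end{equation}
The classical function $P=\frac12|\nabla u|^2+F(u)$ satisfies
$\partial_iP=u_ku_{ik}-u_iu_{kk}$. Therefore, as also noted in
\cite[Lemma 2.1]{HZZ},
\begin{equation}\label{Pfun}
\nabla P=\dv\big(|\nabla u|^2I-\nabla u\otimes\nabla u\big),\qquad
|\nabla P|\le C|\nabla u|\A .
\end{equation}

Let $\mathbf n$ be a Lipschitz extension to $\overline\Omega$ of the inner unit
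normal, and let $N=(\mathbf n,d)/|(\mathbf n,d)|$. This is a Lipschitz map
from $\overline\Omega$ to the unit sphere of $\R^{n+1}$, equal to
$(\mathbf n,0)$ on $\partial\Omega$.

Part (a) of the next result is the inequality of Sternberg and Zumbrun
\cite{SZ}. Part (b) is a boundary version of it, related to those in
\cite[Section 5]{CFRS}.

\begin{proposition}\label{prop-SZ}
Let $\eta$ be Lipschitz in $\overline\Omega$.

{\rm (a)} If $\eta=0$ on $\partial\Omega$, then
$\int_\Omega\A^2\eta^2\le\int_\Omega|\nabla u|^2|\nabla\eta|^2$.

{\rm (b)} If $u\ge0$, then, with no boundary condition on $\eta$,
$$
\int_\Omega\A^2\eta^2\le
C\int_\Omega|\nabla u|^2\big(|\nabla\eta|^2+|DN|^2\eta^2\big).
$$
\end{proposition}

\begin{proof}
(a) By \eqref{Aprop}, \eqref{product}, and \eqref{jacobi},
$$
0\le Q(|\nabla u|\eta)=\sum_jQ(u_j\eta)-\int_\Omega\A^2\eta^2
=\int_\Omega|\nabla u|^2|\nabla\eta|^2-\int_\Omega\A^2\eta^2 .
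$$

(b) Consider the $\R^{n+1}$-valued maps $p=(\nabla u,0)$, $q=|\nabla u|N$, and
$w=p-q$. Since $u\ge0$, we have $w=0$ on $\partial\Omega$. By \eqref{jacobi},
$Q(w_j,\eta^2w_j)=-Q(p_j+q_j,\eta^2w_j)$. Since $|p|=|q|$, we have
$(p+q)\cdot w=0$, so the term containing $f'(u)$ disappears when we sum in
$j$. Thus
$$
0\le\sum_jQ(\eta w_j)=\int_\Omega|w|^2|\nabla\eta|^2
-\eta^2\big(|Dp|^2-|Dq|^2\big)-w_j\nabla(p_j+q_j)\cdot\nabla\eta^2 .
$$
Here $|w|\le2|\nabla u|$ and $|Dp|^2-|Dq|^2=\A^2-|\nabla u|^2|DN|^2$.
Moreover, setting $\nu_{n+1}=0$,
$$
w_j\nabla(p_j+q_j)=p_j\nabla q_j-q_j\nabla p_j
=|\nabla u|^2(\nu_j\nabla N_j-N_j\nabla\nu_j),
$$
whose norm is at most $|\nabla u|^2|DN|+|\nabla u|\A$. Young's inequality
gives the result.
\end{proof}

Next we fix a solution $\phi>0$ of $\Delta\phi+f'(u)\phi=0$ in $\Omega$, as is
customary in the study of stability \cite{FS}. If the first Dirichlet
eigenvalue of $-\Delta-f'(u)$ is zero, $\phi$ is a first eigenfunction. If it
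is positive, $\phi$ is the solution with boundary value $1$, which is positive
by the maximum principle. In both cases $\phi\in W^{2,p}_{\loc}(\Omega)$ for
all $p<\infty$. Set
$$
b=\nabla\log\phi,\qquad \nphi v=\nabla v-vb,\qquad
W_j=\nphi u_j,\qquad W_{jk}=u_{jk}-u_jb_k .
$$
Since $\dv b+|b|^2=-f'(u)$, an integration by parts gives
\begin{equation}\label{ground}
Q(v,\xi)=\int_\Omega\nphi v\cdot\nphi\xi
\end{equation}
whenever $v\in H^1_{\loc}(\Omega)$ and $\xi\in H^1(\Omega)$ has compact
support in $\Omega$. By density and Fatou's lemma,
\begin{equation}\label{fatou}
\int_\Omega|\nphi\xi|^2\le Q(\xi)\qquad\text{for all }\xi\in H^1_0(\Omega).
\end{equation}
Taking $\xi=u_j\eta^2$ in \eqref{jacobi} and using \eqref{ground}, we find
$\int\eta^2|W|^2=-2\int\eta u_jW_j\cdot\nabla\eta$. Hence
\begin{equation}\label{cacc}
\int_\Omega\eta^2|W|^2\le4\int_\Omega|\nabla u|^2|\nabla\eta|^2
\end{equation}
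for Lipschitz $\eta$ with compact support in $\Omega$.

The following is the key step. It holds in every dimension. For an open set
$U\subset\Omega$ we write
$$
\|\Delta u\|_{H^{-1}(U)}=\sup\Big\{\int_U\nabla u\cdot\nabla\xi\ :\
\xi\in C_c^\infty(U),\ \|\nabla\xi\|_{L^2(U)}\le1\Big\}.
$$

\begin{proposition}\label{prop-harm}
Let $U\subset\Omega$ be open and $\delta=\dist(\cdot,\partial U)$. Assume the
Hardy inequality $\|\xi/\delta\|_{L^2}\le\Lambda\|\nabla\xi\|_{L^2}$ for all
$\xi\in C_c^\infty(U)$. Let $G\in L^2_{\loc}(U;\R^n)$ and
$H\in L^2_{\loc}(U)$ satisfy
\begin{equation}\label{repr}
\int_U\xi\Delta u=\int_UG\cdot\nphi\xi+H\xi
\end{equation}
for all Lipschitz $\xi$ with compact support in $U$. Then, for every $\eps>0$,
$$
\|\Delta u\|_{H^{-1}(U)}\le\eps\|\nabla u\|_{L^2(U)}
+C_\eps\big(\|G\|_{L^2(U)}+\|\delta H\|_{L^2(U)}\big),
$$
where $C_\eps$ depends only on $n$, $\Lambda$, and $\eps$.
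\end{proposition}

\begin{proof}
\underline{\it Step 1: balls.} We claim that for every $\eps>0$ there is a
constant $C(n,\eps)$ such that, for concentric balls
$B_s\subset B_{2s}\Subset U$,
\begin{equation}\label{ball}
\|\Delta u\|_{H^{-1}(B_s)}\le\eps\|\nabla u\|_{L^2(B_{2s})}
+C(n,\eps)\big(\|G\|_{L^2(B_{2s})}+s\|H\|_{L^2(B_{2s})}\big).
\end{equation}
Suppose not. Recall that
$\|\Delta u\|_{H^{-1}(B_s)}\le\|\nabla u\|_{L^2(B_s)}$. After translating,
dilating, and normalizing, we obtain functions $u^k\in C^2(B_2)$ with zero
average, and associated $b^k,W^k,G^k,H^k$ satisfying \eqref{cacc} and
\eqref{repr} in $B_2$, such that
$$
\|\nabla u^k\|_{L^2(B_2)}=1,\quad
\|\Delta u^k\|_{H^{-1}(B_1)}>\eps,\quad
\|G^k\|_{L^2(B_2)}+\|H^k\|_{L^2(B_2)}\to0 .
$$
Let $B=B_{3/2}$. By \eqref{cacc}, $W^k$ is bounded in $L^2(B)$. Along a
subsequence, $u^k\rightharpoonup u^\infty$ in $H^1(B_2)$ and
$|W^k|\rightharpoonup\omega$ in $L^2(B)$. We will show that the first
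convergence is locally strong and that $u^\infty$ is harmonic. The index $k$
is omitted in identities valid for each $k$.

Let $\psi\in C^1(\R^n\setminus\{0\})$ be positively homogeneous of degree one,
with $\psi(0)=0$. Then $\psi(\nabla u)$ is locally Lipschitz. By Euler's
identity, $\nphi[\psi(\nabla u)]=\partial_l\psi(\nabla u)W_l$ where
$\nabla u\ne0$, and the left hand side vanishes a.e. where $\nabla u=0$. So
$|\nphi[\psi(\nabla u)]|\le\|\nabla\psi\|_\infty|W|$ a.e. Taking
$\xi=\psi(\nabla u)\zeta$ in \eqref{repr}, with $\zeta\in C_c^\infty(B)$, we get
$$
\psi(\nabla u)\Delta u=-\dv\big(\psi(\nabla u)G\big)
+G\cdot\nphi[\psi(\nabla u)]+H\psi(\nabla u)\quad\text{in }\mathcal D'(B).
$$
Consequently
\begin{equation}\label{small}
\psi(\nabla u^k)\Delta u^k=\dv A_k+e_k,\qquad
A_k\to0\ \text{ and }\ e_k\to0\ \text{ in }L^1(B),
\end{equation}
and each $A_k$ belongs to $L^2(B)$.

The symmetry of $D^2u$ gives $u_lb_i-u_ib_l=W_{il}-W_{li}$. We also have
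$\Delta u=b\cdot\nabla u+\tr W$. Multiplying the first identity by $u_l$ and
summing,
\begin{equation}\label{bnormal}
|\nabla u|^2b_i=u_i\Delta u-u_i\tr W+u_l(W_{il}-W_{li}).
\end{equation}
Fix an index $j$ and a sign, and set
$$
w=(\pm u_j)^+,\qquad \psi_i(p)=\big((\pm p_j)^+\big)^2\frac{p_i}{|p|^2}.
$$
The functions $\psi_i$ are admissible in \eqref{small}. We have
$\partial_i(w^2)=2w^2b_i\pm2wW_{ji}$. Using \eqref{bnormal} and
$w\le|\nabla u|$, this becomes
\begin{equation}\label{gradw}
\partial_i(w^2)=2\psi_i(\nabla u)\Delta u+S_i,\qquad|S_i|\le Cw|W|.
\end{equation}
(Where $\nabla u=0$ this holds with $S_i=0$.) By \eqref{small} and
\eqref{gradw}, Lemma~\ref{allard} applies to $v_k=(w^k)^2$. Hence a
subsequence of $w^k$ converges in $L^2_{\loc}(B)$. Doing this for all $j$ and
both signs, we conclude that
\begin{equation}\label{strong}
\nabla u^k\to\nabla u^\infty\quad\text{strongly in }L^2_{\loc}(B).
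\end{equation}

Let $w^\infty=(\pm u^\infty_j)^+$. Passing to the limit in \eqref{gradw}, with
the help of \eqref{small} and \eqref{strong}, we obtain
$$
\Big|\int(w^\infty)^2\partial_i\zeta\Big|\le C\int w^\infty\omega\,|\zeta|
\qquad\text{for all }\zeta\in C_c^\infty(B).
$$
Thus $(w^\infty)^2\in W^{1,1}_{\loc}(B)$ and
$|\nabla(w^\infty)^2|\le Cw^\infty\omega$. It follows that
$|\nabla\sqrt{(w^\infty)^2+t}\,|\le C\omega$ for all $t>0$, and so
$w^\infty\in H^1(B)$. Therefore $u^\infty\in H^2(B)$.

Finally, \eqref{small} with $\psi(p)=p_i$ shows that
$$
\dv\big(\nabla u^k\otimes\nabla u^k-\tfrac12|\nabla u^k|^2I\big)
=\Delta u^k\,\nabla u^k\to0\quad\text{in }\mathcal D'(B).
$$
By \eqref{strong}, and since $u^\infty\in H^2(B)$, this gives
$\Delta u^\infty\,\nabla u^\infty=0$ a.e. As $D^2u^\infty=0$ a.e. in
$\{\nabla u^\infty=0\}$, the function $u^\infty$ is harmonic in $B$. But then
$$
\|\Delta u^k\|_{H^{-1}(B_1)}\le\|\nabla(u^k-u^\infty)\|_{L^2(B_1)}\to0,
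$$
a contradiction. This proves \eqref{ball}.

\smallskip
\underline{\it Step 2: summation.} Take a Whitney covering of $U$ by balls
$B^i=B_{s_i}(y_i)$, with $s_i=\delta(y_i)/4$, such that the balls
$\frac12B^i$ cover $U$ and the balls $2B^i$ have overlap at most $C$. Note
that $2s_i\le\delta\le6s_i$ in $2B^i$. Let $\chi_i\in C_c^\infty(B^i)$ be a
partition of unity with $|\nabla\chi_i|\le C/s_i$. For
$\xi\in C_c^\infty(U)$, Hardy's inequality gives
$$
\sum_i\|\nabla(\chi_i\xi)\|_{L^2}^2\le C\int_U|\nabla\xi|^2+\xi^2/\delta^2
\le C(1+\Lambda^2)\|\nabla\xi\|_{L^2}^2 .
$$
Writing $\xi=\sum_i\chi_i\xi$ and using Cauchy--Schwarz, we deduce
$$
\|\Delta u\|^2_{H^{-1}(U)}\le
C(1+\Lambda^2)\sum_i\|\Delta u\|_{H^{-1}(B^i)}^2 .
$$
We conclude by applying \eqref{ball} in each $B^i$, with a smaller $\eps$, and
using the bounded overlap.
\end{proof}

We now localize, under the hypotheses of Theorem~\ref{Thm1}. To prove
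\eqref{main} we may dilate $\Omega$ by a large factor. We may thus assume that
$|DN|\le1$ and that, in suitable coordinates centered at any boundary point,
$$
\Omega\cap B_2=\{x\in B_2:x_n>\gamma(x')\},\qquad
\gamma(0)=0,\quad\nabla\gamma(0)=0,\quad|D^2\gamma|\le1,
$$
with $|D^3\gamma|\le1$ as well when $\Omega$ is $C^3$.

Fix $x_0\in\overline\Omega$ and take it as the origin. Write $r=|x|$,
$u_r=x\cdot\nabla u/r$, and $U_\rho=\Omega\cap B_\rho$. Define
$$
\begin{array}{lll}
R=\min\{1,d(x_0)\},& Y=0 &\text{if }x_0\in\Omega,\\[2pt]
R=1,& Y=\big(x'\cdot\nabla\gamma(x')-\gamma(x')\big)e_n
&\text{if }x_0\in\partial\Omega .
\end{array}
$$
In $B_R$ the field $Y$ is Lipschitz, with $|Y|\le Cr^2$ and $|DY|\le Cr$. When
$\Omega$ is $C^3$, also $|D^2Y|\le C$. Set
$$
X=x+Y,\qquad c=X\cdot\nabla u .
$$
In the boundary case $X\cdot\nabla(x_n-\gamma)=x_n-\gamma$. Hence $X$ is
tangent to $\partial\Omega$, and $c=0$ on $\partial\Omega\cap B_R$.

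For $\xi\in H^1_0(U_R)$, \eqref{jacobi} gives
$$
Q(c,\xi)=Q(X_ju_j,\xi)-Q(u_j,X_j\xi)
=\int\nabla X_j\cdot(u_j\nabla\xi-\xi\nabla u_j),
$$
that is,
\begin{equation}\label{eqc}
Q(c,\xi)=-2\int\xi\Delta u+\int\nabla Y_j\cdot(u_j\nabla\xi-\xi\nabla u_j).
\end{equation}

The restriction $n\le9$ enters only in the next result. The test function is
that of \cite[Lemma 2.1]{CFRS}, but the quantity we estimate is different.

\begin{proposition}\label{prop-rad}
Let $2\le n\le9$ and $0<\rho\le R/2$. Then
\begin{equation}\label{rad}
\int_{U_\rho}r^{2-n}|\nphi c|^2\le
C\rho^{2-n}\int_{U_{2\rho}\setminus U_\rho}|\nabla u|^2
+C\int_{U_{2\rho}}r^{3-n}|\nabla u|^2 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\eta$ be Lipschitz with compact support in $B_R$, so that
$c\eta\in H^1_0(U_R)$. Put
$$
Z=\int_\Omega\big(r\eta^2+r^3|\nabla\eta|^2\big)|\nabla u|^2,
$$
and note that $r^2|\nabla\eta^2|\le r\eta^2+r^3|\nabla\eta|^2$. We compute
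$Q(c\eta)$ from \eqref{product} and from \eqref{eqc} with $\xi=c\eta^2$.

For the first term in \eqref{eqc} we integrate by parts twice. There are no
boundary terms, because $c$ vanishes and $X$ is tangent on $\partial\Omega$.
We get
$$
-2\int c\eta^2\Delta u=\int2c\nabla u\cdot\nabla\eta^2
+2\eta^2u_ku_l\,\partial_kX_l-|\nabla u|^2\dv(\eta^2X).
$$
The second term in \eqref{eqc} equals
$$
\int\partial_kY_j\big(c\,u_j\partial_k\eta^2+\eta^2u_ju_l\,\partial_kX_l\big)+J,
$$
where
$$
J=\int\eta^2X_l\,\partial_kY_j\,(u_ju_{lk}-u_lu_{jk}).
$$
The integral preceding $J$ is at most $CZ$ in absolute value. We claim that
also $|J|\le CZ$.

If $u\ge0$, this follows from \eqref{Aprop} and Proposition~\ref{prop-SZ}(b),
applied to $r^{3/2}\eta$:
$$
|J|\le C\int r^2\eta^2|\nabla u|\A
\le C\int r\eta^2|\nabla u|^2+C\int r^3\eta^2\A^2\le CZ .
$$
If $\Omega$ is $C^3$, we write
$u_ju_{lk}-u_lu_{jk}=\partial_l(u_ju_k)-\partial_j(u_lu_k)$ and integrate by
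parts. The two boundary terms contain the factors $X\cdot\mathbf n$ and $c$,
respectively, so they vanish. The remaining terms are bounded by $CZ$, since
$|D^2Y|\le C$. This proves the claim.

Replacing $X$ by $x$ in the other terms also costs at most $CZ$. We arrive at
\begin{multline}\label{Qc}
Q(c\eta)\le\int\Big\{r^2u_r^2|\nabla\eta|^2+2ru_r\nabla u\cdot\nabla\eta^2\\
-\big((n-2)\eta^2+x\cdot\nabla\eta^2\big)|\nabla u|^2\Big\}+CZ .
\end{multline}

Now take $\eta=\zeta\max\{r,s\}^{(2-n)/2}$, where $0<s<\rho$ and
$\zeta\in C_c^\infty(B_{2\rho})$ satisfies $0\le\zeta\le1$, $\zeta=1$ in
$B_\rho$, and $|\nabla\zeta|\le C/\rho$. Then
$Z\le C\int_{U_{2\rho}}r^{3-n}|\nabla u|^2$. The expression in braces in
\eqref{Qc} is nonpositive for $r<s$, and at most $C\rho^{2-n}|\nabla u|^2$ for
$\rho<r<2\rho$. For $s<r<\rho$ it equals
$$
-\kappa\,r^{2-n}u_r^2,\qquad\kappa=\frac{(n-2)(10-n)}4\ge0 .
$$
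Together with \eqref{fatou}, this shows that
$$
\int_\Omega|\nphi(c\eta)|^2+\kappa\int_{U_\rho\setminus U_s}r^{2-n}u_r^2
$$
is bounded by the right hand side of \eqref{rad}. Finally, in
$U_\rho\setminus U_s$ we have $\eta\nphi c=\nphi(c\eta)-c\nabla\eta$ and, since
$n\le9$,
\begin{align*}
c^2|\nabla\eta|^2&\le\frac{(n-2)^2}{2}r^{2-n}u_r^2+Cr^{4-n}|\nabla u|^2\\
&\le14\kappa\,r^{2-n}u_r^2+Cr^{3-n}|\nabla u|^2 .
\end{align*}
Letting $s\downarrow0$ we obtain \eqref{rad}.
\end{proof}

We can now combine Propositions~\ref{prop-harm} and~\ref{prop-rad}.

\begin{proof}[Proof of Theorem \ref{Thm1}]
For $0<\rho\le R$ set
$$
D(\rho)=\rho^{2-n}\int_{U_\rho}|\nabla u|^2,\qquad
E(\rho)=\rho^{2-n}\int_{U_\rho}|\nphi c|^2 .
$$

\underline{\it Step 1: comparison with a harmonic function.} We apply
Proposition~\ref{prop-harm} in $U=U_\rho$, where $\delta=\min\{d,\rho-r\}$.
Hardy's inequality holds in $U_\rho$ with a dimensional constant. Indeed, it
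holds for $\rho-r$ in the ball. In the boundary case it holds for $d$ too, by
the one-dimensional inequality on vertical lines, since $x_n-\gamma(x')\le Cd$
in $U_1$.

Note that $u_j\nabla\xi-\xi\nabla u_j=u_j\nphi\xi-\xi W_j$. Hence \eqref{eqc}
and \eqref{ground} give \eqref{repr} with
$$
G=\tfrac12\big(u_j\nabla Y_j-\nphi c\big),\qquad
H=-\tfrac12\nabla Y_j\cdot W_j .
$$
Using \eqref{cacc} with $\eta=(\delta-t)^+$ and letting $t\downarrow0$, we
have $\|\delta W\|_{L^2(U_\rho)}\le2\|\nabla u\|_{L^2(U_\rho)}$. Since
$|DY|\le C\rho$ in $U_\rho$, Proposition~\ref{prop-harm} yields, for every
$\eps>0$,
\begin{equation}\label{almost}
\rho^{2-n}\|\Delta u\|_{H^{-1}(U_\rho)}^2\le(\eps+C_\eps\rho^2)D(\rho)
+C_\eps E(\rho),
\end{equation}
with $C_\eps$ depending only on $n$ and $\eps$.

Let $h$ be harmonic in $U_\rho$ with $h-u\in H^1_0(U_\rho)$. Then
$$
\|\nabla(u-h)\|_{L^2(U_\rho)}=\|\Delta u\|_{H^{-1}(U_\rho)},\qquad
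\|\nabla h\|_{L^2(U_\rho)}\le\|\nabla u\|_{L^2(U_\rho)},
$$
and $h=0$ on $\partial\Omega\cap B_\rho$. The interior and boundary gradient
estimates for harmonic functions \cite[Chapter 8]{GT} give
$\sup_{U_{\rho/2}}|\nabla h|^2\le C\rho^{-2}D(\rho)$. Therefore, for
$0<\theta\le1/2$,
$$
D(\theta\rho)\le C\theta^2D(\rho)
+2\theta^{2-n}\big((\eps+C_\eps\rho^2)D(\rho)+C_\eps E(\rho)\big).
$$
We choose first $\theta$, then $\eps$, and then $\rho_0\in(0,1/2]$, all
depending only on $n$, so that
\begin{equation}\label{step}
D(\theta\rho)\le\tfrac14D(\rho)+CE(\rho)
\qquad\text{for all }\rho\le\rho_0R .
\end{equation}

\smallskip
\underline{\it Step 2: decay.} We claim that, for some $\alpha\in(0,1)$
depending only on $n$,
\begin{equation}\label{decay}
D(\rho)\le C(\rho/R)^{2\alpha}D(R)\qquad\text{for all }0<\rho\le R .
\end{equation}
Below, $\tau\in(0,\rho_0]$ is a small dimensional number to be chosen.

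Suppose first that $3\le n\le9$. Let $\rho_k=\theta^k\tau R$,
$D_k=D(\rho_k)$, and $S_k=\sum_{j\ge k}D_j$. This sum is finite because
$\nabla u$ is bounded. Since $n\ge3$, we have
$\sum_{\{j:\,\rho_j>r\}}\rho_j^{2-n}\le Cr^{2-n}$. Splitting into annuli,
$\int_{U_{\rho_k}}r^{3-n}|\nabla u|^2\le C\tau S_k$. As
$2\rho_{k+1}\le\rho_k$, \eqref{rad} gives
$$
\sum_{j>k}E(\rho_j)\le C\int_{U_{\rho_{k+1}}}r^{2-n}|\nphi c|^2
\le CD_k+C\tau S_k .
$$
We sum \eqref{step} over $\rho=\rho_j$, $j>k$, and use $D_{k+1}\le CD_k$, to
find
$$
S_k=D_k+D_{k+1}+S_{k+2}\le CD_k+\big(\tfrac14+C\tau\big)S_k .
$$
The constants here do not depend on $\tau$. Taking $C\tau\le1/4$, we get
$S_k\le C_1D_k=C_1(S_k-S_{k+1})$ for a dimensional $C_1>1$. Hence
$$
D_k\le S_k\le(1-1/C_1)^kS_0\le C_1(1-1/C_1)^kD_0,
$$
and \eqref{decay} follows.

If $n=2$, then $D$ is nondecreasing. By \eqref{step} and \eqref{rad}, for
$\rho\le\tau R$,
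$$
D(\theta\rho)\le\tfrac14D(\rho)+C_2\big(D(2\rho)-D(\rho)\big)+C_2\tau D(2\rho).
$$
We add $C_2D(\theta\rho)\le C_2D(\rho)$ and take $C_2\tau\le1/4$. This gives
$(C_2+1)D(\theta\rho)\le(C_2+\frac12)D(2\rho)$, and \eqref{decay} follows by
iteration.

\smallskip
\underline{\it Step 3: proof of \eqref{main}.} We check that
\begin{equation}\label{morrey}
\int_{\Omega\cap B_\rho(x_0)}|\nabla u|^2\le
C\rho^{n-2+2\alpha}\int_\Omega|\nabla u|^2
\quad\text{for }x_0\in\overline\Omega,\ \rho\le1/2 .
\end{equation}
If $x_0\in\partial\Omega$ or $d(x_0)\ge1/2$, this is \eqref{decay}. Otherwise,
let $\bar x\in\partial\Omega$ be a point closest to $x_0$. For
$\rho\ge d(x_0)$ we use $B_\rho(x_0)\subset B_{2\rho}(\bar x)$ and
\eqref{decay} at $\bar x$. For $\rho<d(x_0)$ we use \eqref{decay} at $x_0$,
followed by the case $\rho=d(x_0)$. Morrey's Dirichlet growth theorem
\cite[Theorem 7.19]{GT}, applied to the extension of $u$ by zero, turns
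\eqref{morrey} into \eqref{main}.

\smallskip
\underline{\it Step 4: proof of \eqref{main4}.} We return to the original
domain and place the origin in $\Omega$. As in \cite{C10}, we use
Proposition~\ref{prop-SZ}(a) with $\eta=\min\{|u|/t,1\}$:
$$
\int_\Omega\A^2\eta^2\le\frac1{t^2}\int_{\{|u|<t\}}|\nabla u|^4=:I_t .
$$
Next we test the identity in \eqref{Pfun} with $\eta^2x$. The matrix
$|\nabla u|^2I-\nabla u\otimes\nabla u$ annihilates $\nabla\eta$ and has trace
$(n-1)|\nabla u|^2$. Thus
$$
(n-1)\int_\Omega\eta^2|\nabla u|^2=-\int_\Omega\eta^2x\cdot\nabla P
\le C_\Omega\int_\Omega\eta^2|\nabla u|\A,
$$
and so $\int_\Omega\eta^2|\nabla u|^2\le C_\Omega I_t$. Using Cauchy--Schwarz
in $\{|u|<t\}$, we deduce
$$
\int_\Omega|\nabla u|^2\le C_\Omega I_t+|\Omega|^{1/2}\,t\,I_t^{1/2}.
$$
By \eqref{main} and Young's inequality,
$$
\|u\|_{C^\alpha(\overline\Omega)}\le
C_\Omega\big(I_t^{1/2}+t^{1/2}I_t^{1/4}\big)\le t+C_\Omega' I_t^{1/2},
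$$
which is \eqref{main4}.
\end{proof}

\section{Proof of Theorems \ref{Thm3} and \ref{Thm2}}

In view of \eqref{main}, it remains to bound
$$
\mathcal E=\int_\Omega|\nabla u|^2 .
$$
The following result, valid in every dimension, says that a lower bound on $F$
prevents the energy from concentrating on small sets, also near the boundary.

\begin{proposition}\label{prop-conc}
There exists $\sigma\in(0,|\Omega|/2]$, depending only on $\Omega$, with the
following property. Let $u\ge0$ be a classical semi-stable solution of
\eqref{problem}, and assume that $F\ge-K$ in $[0,\infty)$, with $K\ge0$. Let
$T\ge0$ satisfy $|\{u\le T\}|\ge|\Omega|/2$. Then, for every measurable
$\Sigma\subset\Omega$ with $|\Sigma|\le\sigma$,
\begin{equation}\label{conc}
\int_\Sigma|\nabla u|^2\le\tfrac14\mathcal E
+C_\Omega\Big(K+\max_{[0,T]}F\Big).
\end{equation}
\end{proposition}

\begin{proof}
Proposition~\ref{prop-SZ}(b) with $\eta\equiv1$, together with \eqref{Pfun},
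gives $\int_\Omega|\nabla P|\le C_\Omega\mathcal E$. Let $\overline P$ be the
average of $P$ in $\Omega$. By the Sobolev--Poincar\'e and H\"older
inequalities,
$$
\int_\Sigma|P-\overline P|\le C_\Omega|\Sigma|^{1/n}\mathcal E
\qquad\text{for every measurable }\Sigma\subset\Omega .
$$
Applying this to the set $\{u\le T\}$, where
$P\le\frac12|\nabla u|^2+\max_{[0,T]}F$, we find
$\overline P\le C_\Omega\mathcal E+\max_{[0,T]}F$. Since
$|\nabla u|^2\le2(P+K)$ in $\Omega$,
$$
\int_\Sigma|\nabla u|^2\le
C_\Omega\big(|\Sigma|^{1/n}+|\Sigma|\big)\mathcal E
+2|\Sigma|\Big(K+\max_{[0,T]}F\Big).
$$
This is \eqref{conc} when $|\Sigma|$ is small enough.
\end{proof}

In the two remaining proofs, $z$ is the torsion function of $\Omega$, that is,
$-\Delta z=1$ in $\Omega$ and $z=0$ on $\partial\Omega$. Testing
\eqref{problem} with it gives
\begin{equation}\label{torsion}
\int_\Omega u=\int_\Omega f(u)z .
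\end{equation}

\begin{proof}[Proof of Theorem \ref{Thm3}]
We may assume that $L:=\|u\|_{L^1(\Omega)}>0$.

(i) Take $T=L/\sigma$, $M=2T$, and $\Sigma=\{u>T\}$, so that
$|\Sigma|\le\sigma$. Testing \eqref{problem} with $\min\{u,(M-u)^+\}$, we get
$$
\int_{\{u\le T\}}|\nabla u|^2\le\int_\Sigma|\nabla u|^2
+T|\Omega|\max_{[0,M]}f^+ .
$$
Now \eqref{conc} and the bound $\max_{[0,T]}F\le T\max_{[0,M]}f^+$ lead to
$$
\mathcal E\le2\int_\Sigma|\nabla u|^2+T|\Omega|\max_{[0,M]}f^+
\le\tfrac12\mathcal E+C_\Omega\Big(K+M\max_{[0,M]}f^+\Big).
$$
We absorb $\frac12\mathcal E$ and apply \eqref{main}.

(ii) Here we may take $K=0$. Let $T$ be a median of $u$, so that both
$\{u\le T\}$ and $\{u\ge T\}$ have measure at least $|\Omega|/2$. Then
$T\le2L/|\Omega|$. Since $f$ is nonnegative and nondecreasing, \eqref{torsion}
gives $f(T)\int_{\{u\ge T\}}z\le L$. As $z>0$ in $\Omega$, the last integral is
bounded below by a positive constant depending only on $\Omega$. Hence
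$$
\max_{[0,T]}F\le Tf(T)\le C_\Omega L^2 .
$$
Next, $u$ is superharmonic. Testing with $d^2/(u+L)$ and using
Cauchy--Schwarz,
$$
\int_\Omega\frac{d^2|\nabla u|^2}{(u+L)^2}\le4|\Omega| .
$$
Therefore, for $s\in(0,1)$, the set
$$
\Sigma=\{d<s\}\cup\{u>L/s\}\cup\{d\,|\nabla u|>(u+L)/s\}
$$
has measure at most $C_\Omega s$, and $|\nabla u|\le2L/s^3$ in
$\Omega\setminus\Sigma$. Choose $s$, depending only on $\Omega$, so that
$|\Sigma|\le\sigma$. Then \eqref{conc} gives
$\mathcal E\le\frac14\mathcal E+C_\Omega L^2$, and we conclude by \eqref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
Extend $g$ to a $C^1$ function on $\R$, and let
$\lambda^*/2<\lambda<\lambda^*$. Let $\lambda_1$ and $\varphi_1>0$ be the first
Dirichlet eigenvalue and eigenfunction of $-\Delta$ in $\Omega$. By
\eqref{hypg}, there is a constant $C_3$, independent of $\lambda$, such that
$\lambda_1s\le\frac12\lambda g(s)+C_3$ for all $s\ge0$. Thus
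$$
\int_\Omega\lambda g(u_\lambda)\varphi_1=\lambda_1\int_\Omega u_\lambda\varphi_1
\le\frac12\int_\Omega\lambda g(u_\lambda)\varphi_1+C_3\int_\Omega\varphi_1 ,
$$
and the left hand side is bounded uniformly in $\lambda$. By Hopf's lemma,
$z\le C_\Omega\varphi_1$. Hence \eqref{torsion} bounds
$\|u_\lambda\|_{L^1(\Omega)}$ uniformly in $\lambda$.

Theorem~\ref{Thm3}(i), with $f=\lambda g$ and $K=0$, now shows that the family
$u_\lambda$ is bounded in $C^\alpha(\overline\Omega)$. Therefore
$u_\lambda\to u^*$ uniformly, and $u^*\in C^\alpha(\overline\Omega)$ solves
\eqref{gelfand} with $\lambda=\lambda^*$ in the sense of distributions. By
Schauder theory, $u^*\in C^2(\Omega)$.
\end{proof}

\end{document}
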